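# The rare interaction limit for locally confined hard disks

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gaspard and Gilbert proposed to derive Fourier's law for a lattice of confined hard disks in two steps. The first is to show that, as collisions between disks become rare, their energies converge to a Markov jump process. We prove this for the Hamiltonian dynamics, for any finite number of disks and any absolutely continuous initial law, with a polynomial error bound. We also prove stretched exponential mixing for the flow in a single cell, which is a dispersing billiard with corners.

## 1. Introduction

### 1.1 The problem and previous results

Bunimovich, Liverani, Pellegrinotti and Suhov [BLPS] introduced systems of hard disks in which each disk is trapped in its own cell but can hit its neighbours, and proved ergodicity. Gaspard and Gilbert [GG] argued that when these collisions are rare, the energies follow an explicit Markov jump process, whose hydrodynamic limit should be the heat equation. Sasada [Sa] estimated the spectral gap of that process.

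Its derivation from mechanics has remained open, even for two disks; see [O, §5.2] and [BGST]. Two disks already form a four-dimensional semi-dispersing billiard, for which no suitable bound on correlations is known. The closest results are the following.

- Bálint, Gilbert, Nándori, Szász and Tóth [BGNST] introduced a simpler ball–piston model and supported the analogous limit by heuristics and numerics. A result for that model has been announced (see [BGST]), and a preparatory equidistribution theorem for tables without corners is in [BNST].
- Dolgopyat and Nándori [DN] proved an exponential law for the first collision of two small disks on a Sinai table. Pène and Saussol [PS] proved a Poisson law for the visits of one particle to a corner.
- Energy limits are known for rare collisions with added noise [H], and for geodesic flows with weak smooth coupling [DL].

### 1.2 Results

Tile the plane by unit squares and fix $\rho\in(1/2,1/\sqrt2)$, or by unit equilateral triangles and fix $\rho\in(1/2,1/\sqrt3)$. Put $\ell=\sqrt{4\rho^2-1}$. Choose $N$ tiles and write $i\sim j$ if tiles $i$ and $j$ share a side. Each chosen tile contains a moving disk of unit mass and diameter $\ell+\varepsilon$. Each vertex carries a fixed disk of radius $\rho-(\ell+\varepsilon)/2$. All collisions are elastic.

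The centre $q_i$ of disk $i$ is confined to the cell $Q_i$, the set of points of its tile at distance at least $\rho$ from the vertices. The cells do not depend on $\varepsilon$ and have a common area $|Q|$. A cell has a corner at distance $\ell/2$ from the midpoint of each side of its tile, and its other points are farther from that side. So for small $\varepsilon$, two moving disks can collide only if $i\sim j$ and both are near the facing corners. We call such collisions *binary*.

Put $n=2N$, $x=(q,p)\in\mathbb R^{2n}$ and $\Omega_0=\prod Q_i\times\mathbb R^n$. Let $\Omega_\varepsilon\subset\Omega_0$ be the set of states without overlaps, and $\Phi_\varepsilon^t$ the flow on it. Let $\Phi_0^t$ be the flow of $N$ independent billiards on $\Omega_0$. We record the energies through the speeds $r(x)=(|p_1|,\dots,|p_N|)$, and set
$$r^\varepsilon(t)=r(\Phi_\varepsilon^{t/\varepsilon^3}x).$$

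The Gaspard–Gilbert process $X(t)$ has generator
$$\mathcal AF(r)=\kappa\sum_{i\sim j}\int_0^{2\pi}\!\!\int_0^{2\pi}(r_i\cos\theta-r_j\cos\theta')_+\,[F(r')-F(r)]\,\frac{d\theta\,d\theta'}{4\pi^2},\qquad \kappa=\frac{2\ell^2}{3|Q|^2}.$$
The sum is over unordered pairs. The vector $r'$ agrees with $r$ except that
$$r_i'^2=r_i^2\sin^2\theta+r_j^2\cos^2\theta',\qquad r_j'^2=r_j^2\sin^2\theta'+r_i^2\cos^2\theta .$$

**Theorem 1.**

(a) *Let $f_0$ be any probability density on $\Omega_0$, or on an energy surface $\{|p|=\text{const}>0\}$. Distribute $x$ according to $f_0$ conditioned on $\Omega_\varepsilon$. As $\varepsilon\to0$, $r^\varepsilon$ converges in law in $D([0,\infty),\mathbb R^N)$ to $X$, where $X(0)$ has the law of $r$ under $f_0$.*

(b) *Given $V,T,k$, there is $C$ with the following property. Let $f_0:\mathbb R^{2n}\to[-1,1]$ be Borel, $1$-Lipschitz in $q$, and zero for $|p|>V$. Let $F_1,\dots,F_k:\mathbb R^N\to[-1,1]$ be $1$-Lipschitz, and let $0\le t_1\le\dots\le t_k\le T$. Then for small $\varepsilon$,*
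$$\Big|\int_{\Omega_\varepsilon}f_0\prod_mF_m(r^\varepsilon(t_m))\,dx-\int_{\Omega_0}f_0\;\mathbb E_{r(x)}\prod_mF_m(X(t_m))\,dx\Big|\le C\varepsilon^{1/2}.$$

Part (b) needs no regularity in $p$. By duality it therefore also covers prescribed initial speeds, with the error measured in $L^1$ over those speeds. We do not claim convergence for every individual choice of speeds, uniformity in $N$, or the hydrodynamic limit.

The proof needs a mixing estimate for one cell. Let $\varphi^t$ be the unit-speed flow on $Q\times S^1$, with Liouville probability $m$.

**Theorem 2.** *There are $C,c>0$ such that for all $u,v\in C_c^\infty(\operatorname{int}Q\times S^1)$ and $t\ge0$,*
$$\Big|\int u\cdot v\circ\varphi^t\,dm-m(u)m(v)\Big|\le Ce^{-c\sqrt t}\,\|u\|_{C^7}\|v\|_{C^7}.$$

Without corners, Chernov [C2] proved this rate and Baladi, Demers and Liverani [BDL] proved an exponential one. Rapid mixing theorems such as [M] would not suffice here, because the number of derivatives they require grows with the decay exponent.

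### 1.3 Method

We adapt the idea of Keller and Liverani [KL] for lattices of expanding maps coupled by collisions. A violent interaction can be treated as a perturbation if it preserves bounds on suitable directional derivatives of densities, and if it is rare enough to be switched off at a small price.

Here the price is computed in Corollary 4. The directions are tangent to convex wave fronts, whose invariance is classical [SC]. In place of a Lasota–Yorke inequality we prove that the derivatives grow at most polynomially (Lemma 7). A cancellation of div–curl type (Lemma 5) then lets us smooth both the past and the future at a polynomially small scale. Theorem 2 absorbs all polynomial losses, so no mixing property of the interacting system is needed.

## 2. Switching off the collisions

The quantity $|p|$ is conserved, and in Sections 2–4 we restrict the phase spaces to $|p|<V+3$. Constants never depend on $\varepsilon$. We write $|A|$ for Lebesgue measure.

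Both flows are billiards in $\mathbb R^n$ with boundary pieces $\{\phi_\alpha=0\}$. The *walls* have $\phi_\alpha=|q_i-c|-\rho$, where $c$ is a vertex of tile $i$. For $\Phi_\varepsilon$ there are also the pieces $\phi_\alpha=(|q_i-q_j|-\ell-\varepsilon)/\sqrt2$ with $i\sim j$. Each $\phi_\alpha$ is convex, has unit gradient, and has bounded derivatives near $\prod Q_i$. Distinct pieces meet uniformly transversally.

The flows are defined almost everywhere and preserve Lebesgue measure [CFS, Ch. 6]. Consequently, for a function $G$ of a binary collision,
$$\int_{\Omega_\varepsilon}\ \sum_{\text{binary collisions in }(0,t]}G\ dx=t\int G\,d\nu. \tag{1}$$
Here $\nu$ is the flux measure. For the pair $i\sim j$ it equals
$$((p_i-p_j)\cdot e)_+\,\delta(|q_i-q_j|-\ell-\varepsilon)\,dq\,dp,$$
where $e$ is the unit vector from $q_i$ to $q_j$ and $p$ is incoming. For outgoing velocities, replace $e$ by $-e$. Write $r^-$ and $r^+$ for the speeds before and after the collision.

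**Lemma 3.**

(i) *If $|G|\le1$, then*
$$\int G(r^-,r^+)\,d\nu=\varepsilon^3\kappa\sum_{i\sim j}\int_{\Omega_0}\iint(r_i\cos\theta-r_j\cos\theta')_+\,G(r,r')\,\frac{d\theta\, d\theta'}{4\pi^2}\,dx+O(\varepsilon^4).$$

(ii) *For $t\ge1$, the binary collisions followed or preceded by another one within time $t$ have $\nu$-measure at most $Ct\varepsilon^4$.*

*Proof.* (i) Write $q_i=(-a,y)$ and $q_j=(\ell+b,y')$, with the facing corners at $(0,0)$ and $(\ell,0)$. Near these corners the cells are $|y|\le\ell a+O(a^2)$ and $|y'|\le\ell b+O(b^2)$. Contact means
$$(\ell+a+b)^2+(y-y')^2=(\ell+\varepsilon)^2.$$
This forces $a,b,y,y'=O(\varepsilon)$ and $a+b=\varepsilon+O(\varepsilon^2)$. Integrating out $b$ gives
$$\iint\delta(|q_i-q_j|-\ell-\varepsilon)\,dq_i\,dq_j=\int_0^\varepsilon4\ell^2a(\varepsilon-a)\,da+O(\varepsilon^4)=\tfrac23\ell^2\varepsilon^3+O(\varepsilon^4).$$
In particular $|\Omega_0\setminus\Omega_\varepsilon|=O(\varepsilon^4)$. The other positions contribute $|Q|^{N-2}+O(\varepsilon^4)$. A collision exchanges the components of $p_i$ and $p_j$ along $e$. Using polar coordinates for these velocities, with angles measured from $e$, gives (i).

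(ii) By time reversal it suffices to treat the next binary collision. Until it happens, the disks move independently.

Suppose it involves a disk other than $i,j$. That disk must visit a $C\varepsilon$-neighbourhood of a corner within time $t$. It either starts there or enters through an arc of length $O(\varepsilon)$, so its initial state lies in a set of measure at most $Ct\varepsilon$. This case contributes at most $Ct\varepsilon^4$.

Suppose instead that $i$ and $j$ collide again. Near the facing corners, the inward normals to the walls of $Q_i$ have positive scalar product with $q_i-q_j$, and symmetrically for $Q_j$. Wall reflections there can only increase $\frac{d}{dt}|q_i-q_j|$. So can free flight, and this derivative is initially positive. Hence, before a recollision, one of the disks travels at least a fixed distance $c_0>0$.

Fix the positions and outgoing directions of the two disks. This fixes their geometric paths. The corner angles are nonzero, so a path of length $s$ has at most $C(1+s)$ straight segments [CM, Ch. 2]. Consider the pairs of arclengths $(s_i,s_j)$ at which both disks are within $C\varepsilon$ of the facing corners. They are covered by squares of side $C\varepsilon$, and at most $C(1+s)^2$ of these squares meet the ball of radius $s$ about the origin.

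A recollision requires the ray with direction $(r_i^+,r_j^+)$ to meet one of the squares at a distance between $c_0$ and $Ct$. Summing over dyadic distances, the set of such directions has measure at most
$$C\sum_{1\le2^m\le Ct}4^m\,\varepsilon2^{-m}\le Ct\varepsilon .$$
The flux density is bounded, so integration over the remaining variables gives $Ct\varepsilon^4$. ∎

Let $\Pi g(r)$ be the average of $g$ over $q\in\prod Q_i$ and over the directions of the velocities. This is a conditional expectation, so it contracts $L^1(\Omega_0)$. For $|F|\le1$, define
$$g_F=F(r\circ\Phi_\varepsilon^1)-F(r)\ \text{ on }\Omega_\varepsilon,\qquad g_F=0\ \text{ elsewhere}.$$

**Corollary 4.** *For $L\ge1$:*

(a) $\|\Pi g_F-\varepsilon^3\mathcal AF\|_{L^1(\Omega_0)}\le C\varepsilon^4$;

(b) $\|g_F\circ\Phi_\varepsilon^L-g_F\circ\Phi_0^L\|_{L^1(\Omega_\varepsilon)}\le CL\varepsilon^4$.

*Proof.* (a) Test against a function $\Theta(r)$ with $|\Theta|\le1$. The function $g_F$ is the sum of $F(r^+)-F(r^-)$ over the binary collisions in $(0,1]$. For the first of them, $r(x)=r^-$. The others contribute $O(\varepsilon^4)$, by (1) and Lemma 3(ii). Thus
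$$\int\Theta\,\Pi g_F\,dx=\int\Theta(r^-)[F(r^+)-F(r^-)]\,d\nu+O(\varepsilon^4),$$
and Lemma 3(i) applies.

(b) Let $A\subset\Omega_\varepsilon$ be the set of states with binary collisions in both $[-L,0]$ and $(0,1]$. By (1) and Lemma 3(ii), $|A|\le CL\varepsilon^4$.

The two functions can differ at $x$ only if $x$ has a binary collision in $[0,L]$. If the first function is then nonzero, $\Phi_\varepsilon^Lx\in A$. If the second is nonzero, then $y=\Phi_0^Lx$ lies in $\Omega_\varepsilon$, and its backward $\Phi_0$-orbit reaches a contact configuration within time $L$. The two backward orbits of $y$ agree until the first contact, so $y\in A$, up to a null set. Both flows preserve measure, which gives (b). ∎

## 3. Regularity along wave fronts

### 3.1 The past and the future at small scales

Let $M\ge2$. A compactly supported Lipschitz function $f$ on $\mathbb R^{2n}$ is **$(+,M)$-regular** if there is a smooth field $B$ of symmetric matrices near $\operatorname{supp}f$ such that the vector fields
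$$Z_a=\partial_{q_a}+\sum_bB_{ab}\,\partial_{p_b}\qquad(1\le a\le n)$$
commute, and on $\operatorname{supp}f$
$$0\le B\le M,\qquad \|Z_aB\|,\ |\operatorname{div}Z_a|,\ |f|,\ |Z_af|\le M.$$
Derivatives of Lipschitz functions are understood almost everywhere. Regularity is **strict** if also $B\ge1/M$. A function $g$ is (strictly) **$(-,M)$-regular** if $g(q,-p)$ is (strictly) $(+,M)$-regular.

No bound is imposed on derivatives of $f$ or $B$ in other directions. In our application those can be exponentially large.

**Lemma 5.** *If $f$ is $(+,M)$-regular and $g$ is strictly $(-,M)$-regular, then for every constant vector $v\in\mathbb R^{2n}$,*
$$\Big|\int g\,\partial_vf\,dx\Big|\le CM^6\,|v|\,|\operatorname{supp}f|.$$

*Proof.* Let $Y_a=\partial_{q_a}-\sum_bA_{ab}\partial_{p_b}$ be the fields belonging to $g$. The matrix $H=(A+B)^{-1}$ is smooth near $\operatorname{supp}f\cap\operatorname{supp}g$, and $\|H\|\le M$ on that set. Write $v=\sum_a(z_aZ_a+y_aY_a)$, which means
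$$z+y=v_q,\qquad Bz-Ay=v_p .$$
Then $y=H(Bv_q-v_p)$, so $|y|,|z|\le CM^2|v|$. Integration by parts gives
$$\int g\,\partial_vf=\sum_a\int\big(gz_aZ_af-fy_aY_ag-fgy_a\operatorname{div}Y_a-fg\,Y_ay_a\big).$$
Only the last term is not bounded directly by the hypotheses. Differentiating the equations for $y$ and $z$ gives
$$\sum_aY_ay_a=\sum_{a,b,c}H_{ab}\big[(Y_aB_{bc})z_c-(Y_aA_{bc})y_c\big].$$
We have no bound on $Y_aB$. However, $Z_a-Y_a=\sum_c(A+B)_{ac}\partial_{p_c}$, so
$$\sum_aH_{ab}Y_a=\sum_aH_{ab}Z_a-\partial_{p_b}.$$
Since $\sum_b\partial_{p_b}B_{bc}=\operatorname{div}Z_c$, it follows that
$$\sum_{a,b}H_{ab}\,Y_aB_{bc}=\sum_{a,b}H_{ab}\,Z_aB_{bc}-\operatorname{div}Z_c=O(M^2).$$
Thus $|\sum_aY_ay_a|\le CM^4|v|$, and the lemma follows. ∎

Let $f_\gamma$ denote the convolution of $f$ with a fixed even, nonnegative, compactly supported mollifier at scale $\gamma$. Translates of regular functions are regular, so Lemma 5 gives
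$$\Big|\int(f_\gamma-f)g\Big|=\Big|\int f(g_\gamma-g)\Big|\le CM^6\gamma\,|\operatorname{supp}f|. \tag{2}$$

If $g$ is also supported in $\Omega_0$, then
$$p\mapsto\int g(q,p)\,dq\quad\text{and}\quad\Pi g\quad\text{are }CM^6\text{-Lipschitz}. \tag{3}$$
To see this, apply the lemma with $B=0$ and $f=\psi_1(q)\psi_2((p-p_0)/\gamma)$. Here $\psi_1,\psi_2$ are bump functions, $\psi_1=1$ near $\prod Q_i$, and $\int\psi_2=1$. Divide by $\gamma^n$ and let $\gamma\to0$. This proves the first assertion, and averaging over directions gives the second.

### 3.2 Cutoffs

Let $\Phi$ be either flow. Using its boundary pieces, put $\phi_*=\min_\alpha\phi_\alpha$ and
$$\sigma=\min\Big\{\min_\alpha\max(\phi_\alpha,|p\cdot\nabla\phi_\alpha|),\ \min_{\alpha\ne\beta}\max(\phi_\alpha,\phi_\beta)\Big\}.$$
The function $\sigma$ is Lipschitz. It does not jump at a reflection on a piece $\alpha$. Indeed, $|p\cdot\nabla\phi_\alpha|$ is unchanged, and each term of the first minimum with $\beta\neq\alpha$ is at least $\phi_\beta=\max(\phi_\alpha,\phi_\beta)$.

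Let $U_t$ be the set of states whose orbit on $[0,t]$ has finitely many reflections, none at time $0$ or $t$, and has $\sigma>0$ throughout. This set is open and has full measure, and $\Phi^t$ is a diffeomorphism on it.

Let $G_{t,\delta}\subset U_t$ be the set where $\sigma\ge\delta$ throughout and $\phi_*\ge\delta$ at times $0$ and $t$. On this set every reflection has normal speed at least $\delta$. By convexity, consecutive reflections occur on different pieces, so they are at least $\delta/C$ apart in time. These bounds pass to limits of orbits, so $G_{t,\delta}\cap\{|p|\le V+2\}$ is compact.

For a tangent vector $\xi$ at a point of $U_t$, put $\|\xi\|_t=\sup|D\Phi^s\xi|$, the supremum being over non-reflection times $s\in[0,t]$. For $t\le M$, a **$(t,M)$-weight** is a locally Lipschitz function $w$ on $U_t$ that vanishes outside $G_{t,1/M}$ and satisfies
$$|w|\le M,\qquad |dw(\xi)|\le M\|\xi\|_t .$$

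Put $\chi(u)=\min(1,(u-1)_+)$. For a finite set $S\subset[0,t]$ containing $0$ and $t$, define
$$w_{t,S,\delta}(x)=\chi\Big(\delta^{-1}\min\Big\{\inf_{0\le s\le t}\sigma(\Phi^sx),\ \min_{s\in S}\phi_*(\Phi^sx)\Big\}\Big).$$

**Lemma 6.** *For $\delta\le1$, this is a $(t,C(t+\delta^{-2}))$-weight, and*
$$\int(1-w_{t,S,\delta})\,dx\le C(t+\#S)\,\delta.$$

*Proof.* Parametrize each flight segment affinely by $[0,1]$. Its points depend smoothly on $x$. On $G_{t,\delta}$, the derivatives of the reflection times, and hence of these points, are at most $C\delta^{-1}\|\xi\|_t$. Composing with $\sigma$ and minimizing over the compact parameter set preserves this bound up to a constant. This proves the first claim.

By transversality, $|\{\sigma\le3\delta\}|\le C\delta^2$. An orbit that reaches $\{\sigma\le2\delta\}$ stays in $\{\sigma\le3\delta\}$ for a time at least $\delta/C$. By invariance, the states that do so during $[0,t]$ have measure at most $C(1+t)\delta$. Each $s\in S$ excludes a further set of measure $O(\delta)$. ∎

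### 3.3 Regularity deteriorates only polynomially

**Lemma 7.** *There is $K_0$, independent of $\varepsilon,t,M$, such that the following holds for every $(t,M)$-weight $w$ and all $f,g$ supported in $\{|p|\le V+2\}$.*

- *If $f$ is $(+,M)$-regular, then $(wf)\circ\Phi^{-t}$ is $(+,M^{K_0})$-regular.*
- *If $g$ is $(-,M)$-regular, then $w\cdot g\circ\Phi^t$ is $(-,M^{K_0})$-regular.*

*The functions are extended by zero. Both operations preserve strictness.*

*Proof.* The second assertion follows from the first by time reversal, which preserves the class of weights. The function $wf$ has compact support in $U_t$, so $(wf)\circ\Phi^{-t}$ is Lipschitz with compact support. Below, "polynomial" means bounded by a fixed power of $M$. An orbit starting in $\operatorname{supp}(wf)$ has at most $CM^2$ reflections, at times $t_k$.

*The matrix $B$.* Transport the plane $\{\delta p=B\,\delta q\}$ by $D\Phi^s$. A free flight of duration $u$ acts by
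$$\delta q\mapsto(I+uB)\delta q,\qquad B\mapsto B(I+uB)^{-1}. \tag{4}$$
At a reflection with incoming velocity $p$, put
$$\mathbf n=\nabla\phi_\alpha,\quad c=-p\cdot\mathbf n\ge1/M,\quad R=I-2\mathbf n\mathbf n^{\mathsf T},\quad P=I+p\,\mathbf n^{\mathsf T}/c.$$
The reflection time varies by $\delta t_k=\mathbf n\cdot\delta q^-/c$, and the reflection point by $P\delta q^-$. Differentiating $p^+=Rp$ gives the usual mirror equations
$$\delta q^+=R\,\delta q^-,\qquad B^+=R(B^-+\Theta)R,\qquad\Theta=2c\,P^{\mathsf T}(D^2\phi_\alpha)P. \tag{5}$$
Here $0\le\Theta\le CM$. So the transported plane remains a graph, with $0\le B(s)\le CM^3$. If $B(0)\ge1/M$, then $B(t)\ge1/(M+t)$, which preserves strictness. Moreover, $|\delta q(s)|$ is nondecreasing.

Choose $\xi$ in the initial plane so that $\delta q(t)$ is the $a$-th basis vector. Then $D\Phi^t\xi$ is the new field $Z_a^t$. We have $|\delta q(s)|\le1$ for all $s\le t$, so $\|\xi\|_t$ and all $|\delta t_k|$ are polynomial. Hence so is
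$$Z_a^t\big((wf)\circ\Phi^{-t}\big)=d(wf)(\xi).$$

*The derivative of $B$.* Let $B'(s)$ be the derivative of $B(s)$ with respect to the initial point in direction $\xi$, at fixed $s$. Then $\|B'(0)\|\le CM$. A free flight replaces $B'$ by $(I+uB)^{-1}B'(I+uB)^{-1}$, which does not increase its norm.

At a reflection, the total derivative of $B^\pm$ is $B'(t_k\pm)-(B^\pm)^2\delta t_k$. The derivatives of $R$ and $\Theta$ are polynomial. Differentiating (5) therefore shows that
$$B'(t_k+)-R\,B'(t_k-)R$$
is polynomial, with a bound that does not involve $B'$. Since $R$ is orthogonal, these errors only add up. Thus $B'(s)$ is polynomial for all $s\le t$. In particular so is $Z_a^tB=B'(t)$.

*The divergence.* Since the $Z_a$ commute, there are local coordinates $(q,y)$ in which $Z_a=\partial/\partial q_a$. If $dx=\varrho\,dq\,dy$, then $\operatorname{div}Z_a=Z_a\log\varrho$.

Transport $y$ by the flow. In the resulting coordinates $Z_a^t=\partial/\partial q_a$, so the new fields commute. Lebesgue measure is invariant, so its new density is $\varrho/|\det J|$, where $J$ maps $\delta q(0)$ to $\delta q(t)$. By (4) and (5),
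$$\log|\det J|=\int_0^t\operatorname{tr}B(s)\,ds.$$
Differentiating in direction $\xi$ yields
$$\operatorname{div}Z_a^t=\sum_b\delta q_b(0)\operatorname{div}Z_b-\int_0^t\operatorname{tr}B'(s)\,ds-\sum_k\delta t_k\operatorname{tr}\big(B(t_k-)-B(t_k+)\big).$$
Every term is polynomial. ∎

## 4. Proof of Theorem 1

From now on $L=\varepsilon^{-1/2}$. We use Theorem 2, which is proved independently in Section 5.

**Proposition 8 (loss of memory).** *Fix $K$. Let $f$ be $(+,\varepsilon^{-K})$-regular and let $g$ be strictly $(-,\varepsilon^{-K})$-regular. Suppose both are supported in $\Omega_0\cap\{|p|\le V+1\}$, at distance at least $\varepsilon^K$ from the walls. Suppose also that $g=0$ where $\min_ir_i<\varepsilon^{1/4}$. Then*
$$\Big|\int f\cdot g\circ\Phi_0^L\,dx-\int f\,\Pi g\,dx\Big|\le C_K\varepsilon^4.$$

*Proof.* Let $w=w_{L,\{0,L\},\delta}$ be the cutoff for $\Phi_0$, with $\delta=\varepsilon^{2K+5}$. By Lemma 6, inserting or removing $w$ in the first integral costs $O(\varepsilon^4)$. This remains true if $f$ or $g$ is mollified, because mollification does not increase the supremum norm.

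By Lemma 7, $w\cdot g\circ\Phi_0^L$ is strictly $(-)$-regular, with constant a fixed power of $1/\varepsilon$. By (2), we may replace $f$ by $f_\gamma$ at cost $O(\varepsilon^4)$, provided $\gamma$ is a sufficiently high power of $\varepsilon$. Fix such a $\gamma$.

The smooth function $f_\gamma$ is $(+)$-regular with $B=0$ and constant a fixed power of $1/\varepsilon$. By Lemma 7, $(wf_\gamma)\circ\Phi_0^{-L}$ is also $(+)$-regular with such a constant. Change variables and use (2) again. We may replace $g$ by $g_{\gamma'}$, where $\gamma'$ is a still higher power of $\varepsilon$. Removing $w$, we obtain
$$\int f\cdot g\circ\Phi_0^L=\int f_\gamma\cdot g_{\gamma'}\circ\Phi_0^L+O(\varepsilon^4).$$

Both mollified functions are supported away from the walls, and their $C^7$ norms are bounded by fixed powers of $1/\varepsilon$. Fix the speeds, which we may assume are all at least $\varepsilon^{1/4}/2$. Then $\Phi_0^L$ is the product of the flows $\varphi^{r_iL}$, with $r_iL\ge\varepsilon^{-1/4}/2$.

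Let $\mathcal U_i$ denote composition with the $i$-th flow, and $\Pi_i$ averaging over the $i$-th factor. Then
$$\prod_i\mathcal U_i-\prod_i\Pi_i=\sum_i\Pi_1\cdots\Pi_{i-1}(\mathcal U_i-\Pi_i)\,\mathcal U_{i+1}\cdots\mathcal U_N .$$
Apply Theorem 2 to the $i$-th term, with all other variables frozen. The error is a power of $1/\varepsilon$ times $\exp(-c\varepsilon^{-1/8})$. Integrating over the speeds gives
$$\int f_\gamma\cdot g_{\gamma'}\circ\Phi_0^L=\int f_\gamma\,\Pi g_{\gamma'}+O(\varepsilon^4).$$
By (3), the last integral differs from $\int f\,\Pi g$ by at most $C\varepsilon^{-7K}(\gamma+\gamma')$. This is $O(\varepsilon^4)$ if the powers were chosen high enough. ∎

Let $\|F\|=\sup|F|+\operatorname{Lip}F$, computed on the speeds with $|r|\le V+3$. The jump rates and the maps $r\mapsto r'$ are uniformly Lipschitz, and $|r'|=|r|$. Hence $\mathcal A$ is bounded in this norm. Write $r_{[t]}=r\circ\Phi_\varepsilon^t$.

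**Lemma 9.** *Let $f_0$ and the $F_m$ be as in Theorem 1(b). Let*
$$\Psi=f_0\prod_{m\le j}F_m(r_{[s_m]}),\qquad j\le k,\quad 0\le s_m\le s\le T\varepsilon^{-3}.$$
*Then, with $t=s+L$,*
$$\Big|\int_{\Omega_\varepsilon}\Psi\,\big[F(r_{[t+1]})-F(r_{[t]})-\varepsilon^3\mathcal AF(r_{[t]})\big]\,dx\Big|\le C\varepsilon^{7/2}\|F\|.$$

*Proof.* Assume $\|F\|\le1$. By dominated convergence at fixed $\varepsilon$, we may assume that $f_0$ is also Lipschitz in $p$, with no bound on the constant. After multiplication by a cutoff in $q$ equal to $1$ near $\prod Q_i$, it is $(+,C)$-regular with $B=0$.

Put $f^*=\Psi\circ\Phi_\varepsilon^{-s}$ on $\Omega_\varepsilon$, and $f^*=0$ elsewhere. By Corollary 4(b),
$$\int\Psi\,[F(r_{[t+1]})-F(r_{[t]})]=\int f^*\cdot g_F\circ\Phi_\varepsilon^L=\int f^*\cdot g_F\circ\Phi_0^L+O(\varepsilon^{7/2}). \tag{6}$$

Take $\delta=\varepsilon^8$ and $S=\{0,s_1,\dots,s_j,s\}$. Using the cutoffs for $\Phi_\varepsilon$, define
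$$f=(w_{s,S,\delta}\Psi)\circ\Phi_\varepsilon^{-s},\qquad g=w_{1,\{0,1\},\delta}\;\chi(\varepsilon^{-1/4}\min_ir_i)\;\chi(V+2-|r|)\;g_F .$$

The cutoff excludes reflections at the times $s_m$, so $w_{s,S,\delta}\prod F_m(r_{[s_m]})$ is an $(s,C\varepsilon^{-16})$-weight. By Lemma 7, $f$ is $(+,\varepsilon^{-K})$-regular for a fixed $K$.

Likewise, $g$ is a $(1,C\varepsilon^{-16})$-weight. We have $g=g\cdot\psi\circ\Phi_\varepsilon^1$ for a fixed bump function $\psi$ that equals $1$ on $\Omega_0\cap\{|p|\le V+1\}$ and is supported in $\{|p|\le V+2\}$. Such a $\psi$ is strictly $(-,C)$-regular, using the identity matrix. So $g$ is strictly $(-,\varepsilon^{-K})$-regular, and Proposition 8 applies to $f$ and $g$.

Lemma 6 gives $\|f-f^*\|_{L^1}\le C\varepsilon^5$. By (1) and Lemma 3(i), the states with $\min r_i\le2\varepsilon^{1/4}$ and a binary collision in $(0,1]$ have measure $O(\varepsilon^3\cdot\varepsilon^{1/2})$. Together with Lemma 6, this gives
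$$\|g-g_F\|_{L^1(|p|\le V)}\le C\varepsilon^{7/2}.$$
All four functions are bounded by $2$. Proposition 8 and Corollary 4(a) now show that (6) equals
$$\int f^*\,\Pi g_F+O(\varepsilon^{7/2})=\varepsilon^3\int\Psi\,\mathcal AF(r_{[s]})+O(\varepsilon^{7/2}).$$
Finally, by (1), $r_{[s]}=r_{[t]}$ outside a set of measure $CL\varepsilon^3$. ∎

**Proof of Theorem 1(b).** Put $t_0=0$, $s=t_{k-1}/\varepsilon^3$, $s'=t_k/\varepsilon^3$ and $\Psi=f_0\prod_{m<k}F_m(r^\varepsilon(t_m))$. For integers $0\le j\le s'-s$, consider
$$I_j=\int\Psi\cdot(e^{j\varepsilon^3\mathcal A}F_k)(r_{[s'-j]})\,dx .$$
We have $e^{\varepsilon^3\mathcal A}=I+\varepsilon^3\mathcal A+O(\varepsilon^6)$ in operator norm. So Lemma 9 gives $|I_j-I_{j+1}|\le C\varepsilon^{7/2}$ as long as $s'-j-1\ge s+L$. There are at most $T\varepsilon^{-3}$ such steps.

The remaining time interval has length at most $L+1$. It costs $O(L\varepsilon^3)$, by (1) and the boundedness of $\mathcal A$. Hence
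$$\int\Psi\,F_k(r^\varepsilon(t_k))=\int\Psi\cdot(e^{(t_k-t_{k-1})\mathcal A}F_k)(r^\varepsilon(t_{k-1}))+O(\varepsilon^{1/2}).$$
Induction on $k$, together with $|\Omega_0\setminus\Omega_\varepsilon|=O(\varepsilon^4)$, proves (b). ∎

**Proof of Theorem 1(a).** We first prove tightness under normalized Lebesgue measure on $\Omega_\varepsilon\cap\{|p|\le V\}$, which is stationary. Part (b) gives convergence of the finite-dimensional distributions.

Let $n_\eta$ count the binary collisions in the rescaled time interval $(0,\eta]$. By (1) and Lemma 3(i), $\mathbb En_\eta\to\eta\Lambda$, where $\Lambda$ is the mean jump rate of $X$ at time $0$. The portmanteau theorem gives
$$\liminf_{\varepsilon\to0}\mathbb P(n_\eta\ge1)\ge\mathbb P(X(\eta)\ne X(0))\ge\eta\Lambda-C\eta^2 .$$
Since $\mathbb P(n_\eta\ge2)\le\mathbb En_\eta-\mathbb P(n_\eta\ge1)$, we get $\limsup\mathbb P(n_\eta\ge2)\le C\eta^2$.

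By stationarity, the probability of two jumps in $[0,T]$ less than $\eta/2$ apart has upper limit $O(\eta)$. So does the probability of a jump in $[0,\eta]$. The paths are bounded and piecewise constant, so this proves tightness.

A compactly supported Lipschitz density is dominated by a multiple of such a stationary measure. Tightness and (b) therefore give (a) for these densities. They are dense in $L^1(\Omega_0)$, and approximation in total variation gives (a) for every density on $\Omega_0$.

For a density on an energy surface, multiply $p$ by an independent factor $c$, uniform on $[1,2]$. This produces a density on $\Omega_0$. It transforms both processes by $r(t)\mapsto c\,r(ct)$. Since $c$ is determined by the new value of $|r(0)|$, the continuous mapping theorem undoes the transformation. ∎

## 5. Proof of Theorem 2

Notation in this section is independent of Sections 2–4. We follow the Laplace transform method of Pollicott [P], Dolgopyat [D] and Melbourne [M]. We also use the familiar identification of temporal distance with symplectic area; see [Li]. The point is to obtain a cancellation that is uniform in the frequency.

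Let $\mathcal M$ be the collision space of $Q$, $\mathcal T$ the billiard map, $h$ the free path, and $\nu_0$ the smooth invariant probability. The form $\lambda=p\cdot dq$ on $\mathcal M$ satisfies
$$dh=\mathcal T^*\lambda-\lambda, \tag{7}$$
and $d\lambda$ is a nonzero constant multiple of the area form of $\nu_0$.

### 5.1 The tower

The map $\mathcal T$ has a Young tower [Y] with exponential tails. Chernov [C1] constructed it for dispersing tables with corners under an additional assumption, used to obtain an expansion estimate. De Simoi and Tóth [DT] proved that estimate for all such tables with bounded horizon and no cusps, which includes our cells.

We use this result in its standard symbolic form, obtained from the natural extension of the return map to Young's horseshoe. There are a countable alphabet $I$, a probability $\mu$ on $I^{\mathbb Z}$ invariant under the shift $S$, a return time $\tau(\omega)=\tau(\omega_0)\ge1$, a number $\theta<1$, and an almost everywhere defined map $\pi:I^{\mathbb Z}\to\mathcal M$. Write $\omega=(\alpha,\beta)$, with past $\alpha=(\omega_j)_{j<0}$ and future $\beta=(\omega_j)_{j\ge0}$. The following hold.

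**(Y1)** $\int e^{c\tau}d\mu<\infty$ for some $c>0$, and $\pi S=\mathcal T^\tau\pi$. The measure $\sum_{j\ge0}(\mathcal T^j\pi)_*(\mu|_{\tau>j})$ is a multiple of $\nu_0$.

**(Y2)** The conditional probability $J(\beta)=\mu(\beta_0\mid\beta_1,\beta_2,\dots)$ is positive. If $\beta,\beta'$ agree in places $0,\dots,k$, then $|\log J(\beta)-\log J(\beta')|\le C\theta^k$.

**(Y3)** The point $\pi(\alpha,\beta)$ is the intersection of a local unstable curve $W^u(\alpha)$ and a local stable curve $W^s(\beta)$. These curves form a rectangle: unstable curves are increasing in the usual coordinates, stable curves are decreasing, curves of one family are equal or disjoint, and curves of different families meet exactly once. The return map sends stable curves into stable curves, and its inverse branches send unstable curves into unstable curves. For $j\ge0$, $\mathcal T^j$ is smooth on $W^s$ and $\mathcal T^{-j}$ is smooth on $W^u$, with images of length at most $C\theta^j$.

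Property (Y1) gives $\pi_*\mu\le C\nu_0$. Property (Y2) gives $\mu\ge c_1\,\mu^-\times\mu^+$ for some $c_1>0$, where $\mu^-,\mu^+$ are the laws of $\alpha,\beta$. It also gives a spectral gap for the transfer operator
$$\mathcal L_0f(\beta)=\sum_{a\in I}J(a\beta)f(a\beta)$$
on bounded Lipschitz functions for the symbolic metric with parameter $\theta$ [AD].

The flow is a factor of the suspension of $S$ with roof $H=\sum_{j<\tau}h\circ\mathcal T^j\circ\pi\le C\tau$. In particular it is ergodic.

### 5.2 Regularity of the roof and the observables

Write $\omega\approx_k\omega'$ if the sequences agree in places $-k,\dots,k$. In that case, join $\pi\omega$ to $\pi\omega'$ through $\pi(\alpha,\beta')$ by an unstable arc and a stable arc. By (Y3), the images of this path under $\mathcal T^j$, for $0\le j\le\tau$, have length at most $C\theta^k$. By (7), the times of the $j$-th collisions also differ by at most $C\theta^k$. In particular $|H(\omega)-H(\omega')|\le C\theta^k$.

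Apply Sinai's lemma, with $\psi(\alpha,\beta)=\sum_{j\ge0}[HS^j(\alpha,\beta)-HS^j(\alpha_*,\beta)]$ for a fixed past $\alpha_*$. After enlarging $\theta$, we get
$$H=\bar H+\psi-\psi\circ S.$$
Here $\bar H$ depends only on $\beta$, $\psi$ is bounded, and both vary by at most $C\theta^k$ when $\omega\approx_k\omega'$.

For an observable $u$ with $\|u\|_{C^1}\le1$, define
$$u_z(\omega)=\int_0^{H(\omega)}e^{z(t-\psi(\omega))}\,u(\varphi^t\pi\omega)\,dt,$$
and put $\langle z\rangle=2+|z|$. Fix $\eta>0$. Comparing the $\tau$ flight segments one at a time, we obtain, for sufficiently small $|\operatorname{Re}z|$,
$$|u_z|\le Ce^{\eta\tau},\qquad|u_z(\omega)-u_z(\omega')|\le C\langle z\rangle\theta^ke^{\eta\tau}\quad\text{if }\omega\approx_k\omega'. \tag{8}$$

### 5.3 The temporal distance has a density

Define
$$D(\alpha,\alpha',\beta,\beta')=\sum_{j\in\mathbb Z}\big[HS^j(\alpha,\beta)-HS^j(\alpha,\beta')+HS^j(\alpha',\beta')-HS^j(\alpha',\beta)\big].$$
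By (7), the terms with $j\ge0$ telescope to integrals of $\lambda$ along two stable arcs. The terms with $j<0$ telescope to integrals along two unstable arcs. Together they give $\oint\lambda$ around the quadrilateral bounded by the four curves. By Stokes' theorem, $|D|$ is a constant multiple of the $\nu_0$-measure of that quadrilateral.

Order each family of curves by its intersections with a curve of the other family. Let $\zeta^u(\alpha)$ be the $\mu^-$-probability that an unstable curve precedes $W^u(\alpha)$, and define $\zeta^s(\beta)$ similarly. Single curves have probability zero, because $\pi_*\mu\le C\nu_0$. So $\zeta^u$ and $\zeta^s$ are uniformly distributed on $[0,1]$.

The quadrilateral contains $\pi(\alpha'',\beta'')$ whenever the two corresponding curves lie between its sides. Using $\nu_0\ge c\,\pi_*(\mu^-\times\mu^+)$, we get
$$|D(\alpha,\alpha',\beta,\beta')|\ge c\,|\zeta^u(\alpha)-\zeta^u(\alpha')|\,|\zeta^s(\beta)-\zeta^s(\beta')|.$$
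Also,
$$D(\alpha,\alpha',\beta,\beta')-D(\alpha,\alpha',\beta'',\beta')=D(\alpha,\alpha',\beta,\beta'').$$

Take the four arguments of $D$ independent, with laws $\mu^-,\mu^-,\mu^+,\mu^+$. Given $\alpha,\alpha',\beta'$, the last two displays show that the conditional law of $D$ has density at most $C/|\zeta^u(\alpha)-\zeta^u(\alpha')|$. Hence $D$ has an absolutely continuous law. By the Riemann–Lebesgue lemma and continuity,
$$\sup_{|b|\ge b_0}|\mathbb Ee^{ibD}|<1\qquad\text{for every }b_0>0.$$

Fix a future $\beta_*$ and put
$$\Delta(\alpha,\beta)=\sum_{j\ge1}\big[\bar HS^{-j}(\alpha,\beta)-\bar HS^{-j}(\alpha,\beta_*)\big].$$
Coboundaries cancel in $D$, so $D=\Delta(\alpha,\beta)-\Delta(\alpha,\beta')+\Delta(\alpha',\beta')-\Delta(\alpha',\beta)$. For $|A|,|G|\le1$, split off $c_1\mu^-\times\mu^+$ from $\mu$ and apply Cauchy–Schwarz twice. For $|b|\ge b_0$ this gives
$$\Big|\int A(\alpha)G(\beta)e^{-ib\Delta}\,d\mu\Big|\le1-c_1+c_1|\mathbb Ee^{ibD}|^{1/4}\le1-c_2, \tag{9}$$
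with $c_2=c_2(b_0)>0$.

### 5.4 The resolvent

Put $\mathcal L_zf=\mathcal L_0(e^{-z\bar H}f)$. By the exponential tails, this family is analytic near the imaginary axis. Its leading eigenvalue near $z=0$ is $1-z\mu(H)+O(z^2)$. So for some $b_0>0$, $(I-\mathcal L_z)^{-1}$ is meromorphic on $|z|<3b_0$, with only a simple pole at $0$.

Write $|f|_\theta$ for the Lipschitz seminorm. Summing over inverse branches gives
$$|\mathcal L_{ib}^jf|_\theta\le C_1\langle b\rangle\|f\|_\infty+\theta^j|f|_\theta .$$
Use the norm $\|f\|_b=\max\{\|f\|_\infty,\ |f|_\theta/(2C_1\langle b\rangle)\}$. Then $\|\mathcal L_{ib}^j\|_b\le3/2$ for all $j$.

Let $|b|\ge b_0$, $\|f\|_b\le1$ and $j=\lceil C_2\log\langle b\rangle\rceil$. For a suitable function $G$ with $|G|=1$,
$$\int|\mathcal L_{ib}^jf|\,d\mu=\int G(\beta)\,f(S^{-j}\omega)\exp\Big(-ib\sum_{k=1}^j\bar H(S^{-k}\omega)\Big)d\mu .$$
Up to an error $C\langle b\rangle\theta^j$, the integrand has the form in (9). So the integral is at most $1-c_2/2$ if $C_2$ is large.

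Increasing $C_2$ if necessary, the spectral gap of $\mathcal L_0$ gives
$$|\mathcal L_{ib}^{2j}f|\le\mathcal L_0^j|\mathcal L_{ib}^jf|\le1-c_2/4 .$$
The seminorm part of $\|\mathcal L_{ib}^{2j}f\|_b$ is at most $1/2+\theta^{2j}\le3/4$. Thus $\mathcal L_{ib}^{2j}$ is a uniform contraction, and
$$\|(I-\mathcal L_{ib})^{-1}\|_b\le C\log\langle b\rangle .$$

Exponential tails give $\|\mathcal L_{a+ib}-\mathcal L_{ib}\|_b\le C|a|$ for small $|a|$. A Neumann series extends the resolvent bound, for $|b|\ge b_0$, to the region
$$\mathcal R=\{a+ib:\ |a|\le c/\log\langle b\rangle\}.$$

### 5.5 The Laplace transform

Let $\mathcal C(t)=\int u\cdot v\circ\varphi^t\,dm$, with $\|u\|_{C^1},\|v\|_{C^1}\le1$. Write $\bar H_j$ and $\tau_j$ for Birkhoff sums under $S$. For $\operatorname{Re}z>0$, splitting according to the number of returns gives
$$\mu(H)\,\widehat{\mathcal C}(z)=E_0(z)+\sum_{j\ge1}\int u_z\,e^{-z\bar H_j}\,v_{-z}\circ S^j\,d\mu .$$
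The term $E_0$ corresponds to no return. It is analytic and bounded for small $|\operatorname{Re}z|$.

Choose $\eta$ so small that $\|\mathcal L_0e^{2\eta\tau}\|_\infty\le\theta^{-1/2}$. Then $\int e^{2\eta\tau_j}d\mu\le\theta^{-j/2}$. Take $|\operatorname{Re}z|$ small enough that (8) holds and $|\operatorname{Re}z|\,|\bar H|\le\eta\tau$.

Taking differences of conditional expectations in (8), write $u_z=\sum_{k\ge0}u^{(k)}$. Here $u^{(k)}$ depends only on places $-k,\dots,k$, is analytic in $z$, and satisfies $|u^{(k)}|\le C\langle z\rangle\theta^ke^{\eta\tau}$. Decompose $v_{-z}=\sum_lv^{(l)}$ in the same way.

The terms with $j\le k+l$ sum to an analytic function bounded by
$$C\langle z\rangle^2\sum_{k,l}(k+l)\,\theta^{(k+l)/2}\le C\langle z\rangle^2.$$
A term with $j>k+l$ equals $\int(\mathcal L_z^{j-k-l-1}U_k)\,V_l\,d\mu$, where
$$U_k=\mathcal L_z^{k+1}\mathcal L_0^k(u^{(k)}\circ S^k),\qquad V_l=e^{-z\bar H_l}\,v^{(l)}\circ S^l .$$
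The function $u^{(k)}\circ S^k$ is constant on each of the inverse branches of length $2k+1$ that define $U_k$. Summing over these branches, and using the moment bound above, gives
$$\|U_k\|_\infty+|U_k|_\theta\le C\langle z\rangle^2\theta^{k/2},\qquad\|V_l\|_{L^1}\le C\langle z\rangle\theta^{l/2}.$$

For small real $z>0$, the spectral radius of $\mathcal L_z$ is less than $1$. So the terms with $j>k+l$ sum to
$$\int\Big[(I-\mathcal L_z)^{-1}\sum_kU_k\Big]\sum_lV_l\,d\mu .$$
Hence $\widehat{\mathcal C}$ continues meromorphically to $\mathcal R$. It is $O(\langle z\rangle^4)$ away from $0$, and its only possible singularity is a simple pole at $0$. By ergodicity the residue is $m(u)m(v)$.

Finally, suppose $\|u\|_{C^7},\|v\|_{C^7}\le1$. Apply the preceding result to $\mathcal C_1=(1+d/dt)^6\mathcal C$. This is the correlation of $u$ with $(1+p\cdot\nabla_q)^6v$, which has the same mean as $v$. We have
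$$\mathcal C(t)=\int_0^t\frac{s^5e^{-s}}{5!}\,\mathcal C_1(t-s)\,ds+O(e^{-t/2}).$$
The integral has Laplace transform $\widehat{\mathcal C}_1(z)/(1+z)^6$, which is $O(\langle z\rangle^{-2})$ in $\mathcal R$ away from $0$. Move the inversion contour to the left boundary of $\mathcal R$. This gives
$$|\mathcal C(t)-m(u)m(v)|\le C\int_{\mathbb R}e^{-ct/\log\langle b\rangle}\langle b\rangle^{-2}\,db+Ce^{-t/2}\le Ce^{-c'\sqrt t},$$
where the integral is split at $\log\langle b\rangle=\sqrt t$. ∎

## References

[AD] J. Aaronson, M. Denker, Local limit theorems for partial sums of stationary sequences generated by Gibbs–Markov maps, *Stoch. Dyn.* 1 (2001).

[BDL] V. Baladi, M. Demers, C. Liverani, Exponential decay of correlations for finite horizon Sinai billiard flows, *Invent. Math.* 211 (2018).

[BGNST] P. Bálint, T. Gilbert, P. Nándori, D. Szász, I. P. Tóth, On the limiting Markov process of energy exchanges in a rarely interacting ball-piston gas, *J. Stat. Phys.* 166 (2017); arXiv:1510.06408.

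[BGST] P. Bálint, T. Gilbert, D. Szász, I. P. Tóth, What mathematical billiards teach us about statistical physics?, arXiv:2009.06284.

[BLPS] L. Bunimovich, C. Liverani, A. Pellegrinotti, Yu. Suhov, Ergodic systems of n balls in a billiard table, *Comm. Math. Phys.* 146 (1992).

[BNST] P. Bálint, P. Nándori, D. Szász, I. P. Tóth, Equidistribution for standard pairs in planar dispersing billiard flows, *Ann. Henri Poincaré* 19 (2018).

[C1] N. Chernov, Decay of correlations and dispersing billiards, *J. Stat. Phys.* 94 (1999).

[C2] N. Chernov, A stretched exponential bound on time correlations for billiard flows, *J. Stat. Phys.* 127 (2007).

[CFS] I. Cornfeld, S. Fomin, Ya. Sinai, *Ergodic Theory*, Springer, 1982.

[CM] N. Chernov, R. Markarian, *Chaotic Billiards*, AMS, 2006.

[D] D. Dolgopyat, Prevalence of rapid mixing in hyperbolic flows, *Ergodic Theory Dynam. Systems* 18 (1998).

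[DL] D. Dolgopyat, C. Liverani, Energy transfer in a fast-slow Hamiltonian system, *Comm. Math. Phys.* 308 (2011).

[DN] D. Dolgopyat, P. Nándori, The first encounter of two billiard particles of small radius, preprint, 2016.

[DT] J. De Simoi, I. P. Tóth, An expansion estimate for dispersing planar billiards with corner points, *Ann. Henri Poincaré* 15 (2014); arXiv:1212.6897.

[GG] P. Gaspard, T. Gilbert, Heat conduction and Fourier's law by consecutive local mixing and thermalization, *Phys. Rev. Lett.* 101 (2008); Heat conduction and Fourier's law in a class of many particle dispersing billiards, *New J. Phys.* 10 (2008).

[H] F. Huveneers, Energy transport through rare collisions, arXiv:1106.5991.

[KL] G. Keller, C. Liverani, Map lattices coupled by collisions, *Comm. Math. Phys.* 291 (2009).

[Li] C. Liverani, On contact Anosov flows, *Ann. of Math.* 159 (2004).

[M] I. Melbourne, Rapid decay of correlations for nonuniformly hyperbolic flows, *Trans. Amer. Math. Soc.* 359 (2007).

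[O] S. Olla, Role of conserved quantities in Fourier's law for diffusive mechanical systems, arXiv:1905.07762.

[P] M. Pollicott, On the rate of mixing of Axiom A flows, *Invent. Math.* 81 (1985).

[PS] F. Pène, B. Saussol, Spatio-temporal Poisson processes for visits to small sets, arXiv:1803.06865.

[Sa] M. Sasada, Spectral gap for stochastic energy exchange model with nonuniformly positive rate function, *Ann. Probab.* 43 (2015).

[SC] Ya. Sinai, N. Chernov, Ergodic properties of certain systems of two-dimensional discs and three-dimensional balls, *Russian Math. Surveys* 42 (1987).

[Y] L.-S. Young, Statistical properties of dynamical systems with some hyperbolicity, *Ann. of Math.* 147 (1998).
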